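# The coincidence set and optimal regularity in the planar biharmonic obstacle problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the biharmonic obstacle problem with zero obstacle in the plane, with no assumption on the solution or its free boundary. We prove that the coincidence set is locally connected, and so has locally finitely many components. We deduce that every solution is locally $C^{2,1/2}$, which is optimal by an example of Aleksanyan. Moreover, the Hessian is locally Lipschitz on the coincidence set, and the solution is $C^{2,\alpha}$ for all $\alpha<1$ outside a discrete set. Finally, we show that local connectedness and Hölder continuity of the Hessian both fail for general $C^\infty$ obstacles.

## 1 Introduction

Let $\Omega\subset\mathbb R^2$ be a domain. A clamped plate above a flat support minimises $\int_\Omega(\Delta u)^2$ among nonnegative functions with given boundary values of $u$ and $\partial u/\partial\nu$. A minimiser satisfies
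$$u\ge0,\qquad \Delta^2u\ge0,\qquad \operatorname{supp}\Delta^2u\subset\{u=0\}.\tag{1.1}$$
We call any $u\in W^{2,2}_{loc}(\Omega)$ satisfying (1.1) a *solution*. Every biharmonic obstacle reduces to this case by subtraction. We write $\Lambda=\{u=0\}$ for the coincidence set, $\Omega_u=\{u>0\}$, and $\Gamma_u=\partial\Omega_u\cap\Omega$ for the free boundary.

Frehse [9, 10] proved that solutions are locally in $W^{3,2}\cap C^{1,1}$. Caffarelli and Friedman [5] proved that $u\in C^2$ in the plane, and that $\Lambda$ lies on a $C^1$ curve near points where $\Delta u>0$. They also showed that the modulus of continuity of $D^2u$ admits no a priori estimate. Aleksanyan [1] obtained $C^{1,\alpha}$ free boundaries and $C^{2,1}$ solutions when $u$ is almost one-dimensional and $\Omega_u$ is an NTA domain. She gave a planar solution that is $C^{2,1/2}$ and no better, and listed the optimal regularity as an open question; see also the survey [7].

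The main obstruction is that infinitely many small components of $\Lambda$ might accumulate. For second order problems in the plane, results excluding this go back to Lewy [14] and Sakai [17]. Schild [18] studied the coincidence set for the biharmonic operator with a thin obstacle, where the curve carrying the contact is prescribed. We prove the following for every solution of (1.1).

- The set $\Lambda$ is locally path connected. Each compact subset of $\Omega$ meets only finitely many of its components (Theorem 3.8).
- The solution belongs to $C^{2,1/2}_{loc}(\Omega)$ (Theorem 4.2).
- Outside a discrete set, it is $C^{2,\alpha}$ for every $\alpha<1$ (Theorem 4.3).

All our arguments are two-dimensional, and the constants necessarily depend on the solution.

In Section 2 we derive pointwise estimates near $\Lambda$. The first is related to inequalities in [8, 15]. We then introduce the maps
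$$\Phi^c(z)=z-\frac{2\nabla u(z)}{\Delta u(z)+c},\qquad c\ge0.$$
They fix $\Lambda$, and their components obey a maximum principle across the free boundary.

In Section 3 we prove local connectedness. Where $\Delta u>0$, the key step is a unique continuation theorem for $\Delta^2u$. We reduce it to the principle, known from [4, 12, 13], that a holomorphic function with boundary values in a sector cannot vanish to infinite order. Where $\Delta u=0$, we show that all blow-ups of $\Lambda$ are convex. As in the Radó–Kneser–Choquet argument (compare [2]), a zero of $\det D\Phi^c$ produces four nodal domains. We exclude these by Carleman's inequality [6], and then apply Sakai's classification of null quadrature domains [16].

In Section 4 the same nodal domains show that $D^2u$ is Lipschitz on $\Lambda$, and Beurling's estimate gives the exponent $1/2$. We end with examples. Two auxiliary estimates are proved in the appendices.

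## 2 Basic properties of the solution

We write $z=x+iy=(x,y)$ and
$$v=\Delta u,\qquad \mu=\Delta^2u,\qquad d(z)=\operatorname{dist}(z,\Lambda).$$
Unless stated otherwise, constants may depend on $u$.

### 2.1 The potential representation

By [5], whose proof is local, $u\in C^2(\Omega)$. Let $E(z)=\frac1{8\pi}|z|^2\log|z|$. In a disc $B\Subset\Omega$,
$$u(z)=h(z)+\int_BE(z-\xi)\,d\mu(\xi),\tag{2.1}$$
with $h$ biharmonic. At every point of $B$,
$$v=\Delta h+\frac1{2\pi}\int_B(1+\log|z-\xi|)\,d\mu,\qquad u_{zz}=h_{zz}+\frac1{16\pi}\int_B\frac{\bar z-\bar\xi}{z-\xi}\,d\mu.\tag{2.2}$$
Since $v$ is continuous, $\mu$ has no atoms and
$$\lim_{r\to0}\ \sup_{z\in B_r(z_0)}\int_{B_r(z_0)}\big|\log|z-\xi|\big|\,d\mu(\xi)=0.\tag{2.3}$$

On $\Lambda$ we have $\nabla u=0$ and $D^2u\ge0$. At a non-isolated point of $\Lambda$ the Hessian is singular, so for some unit vector $\nu$,
$$D^2u=v\,\nu\otimes\nu,\qquad v=4|u_{zz}|.\tag{2.4}$$

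A locally bounded sequence of solutions with nonnegative Laplacians has a subsequence converging in $C^1_{loc}$ to a solution. Indeed, the Laplacians are subharmonic and bounded in $L^1_{loc}$, hence locally bounded.

### 2.2 Pointwise estimates

**Lemma 2.1.** *Each point of $\Lambda$ has a neighbourhood in which, on $\Omega_u$,*
$$v>0,\qquad|\nabla u|^2\le8uv,\qquad u+d|\nabla u|+d^2|D^2u|+d^3|\nabla v|\le Cd^2v.\tag{2.5}$$

*Proof.* Let the point be $0$, and let $\eta=\rho^2-|z|^2$ with $\rho$ small. For $\varepsilon>0$ put
$$f=\log(u+\varepsilon),\quad g=|\nabla f|^2,\quad Q=\frac v{u+\varepsilon},\quad H=\frac g4-Q.$$
In $\Omega_u$ we have $\Delta f=Q-g$ and $\Delta Q+2\nabla f\cdot\nabla Q=-Q^2$. Hence
$$\Delta H+\tfrac52\nabla f\cdot\nabla H=\tfrac12\big|D^2f+\tfrac14\nabla f\otimes\nabla f\big|^2-\tfrac1{32}g^2+Q^2.$$
The matrix on the right has trace $-(H+g/2)$. So the right side is at least $\frac18(H+g/2)^2$ where $H\ge0$.

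Since $H\le0$ on $\Lambda$, a positive maximum of $\eta^2H$ over $B_\rho$ is attained in $\Omega_u$. There $(H+g)^2\le CH(\eta^{-2}+\eta^{-1}\sqrt g)$, so $\eta^2H\le C$. Letting $\varepsilon\to0$, we find $C_1$ such that $w=v+C_1u$ satisfies
$$w\ge u,\qquad|\nabla u|^2\le4uw$$
near $0$. In particular $|\Delta w|\le Cw$ in $\Omega_u$.

Let $z\in\Omega_u$ be near $0$, and let $d=d(z)$. The means of $w$ on circles about $z$ of radius less than $d$ are at most $Cw(z)$. If $s=d-|z'-z|>0$, the local maximum estimate gives
$$w(z')\le Cs^{-2}\int_{B_s(z')}w\le Cw(z)\,d/s.$$
Integrating $|\nabla\sqrt u|\le\sqrt w$ from $z$ to a nearest point of $\Lambda$, we obtain $u\le Cd^2w$. Thus $w\le2v$ when $d$ is small. The remaining bounds follow from Harnack's inequality for $v$ and interior estimates in $B_{d/2}(z)$. ∎

Set $Z=\nabla u/v$ in $\Omega_u$ and $Z=0$ on $\Lambda$, and let $\ell=|Z|$. By (2.5), $Z$ is Lipschitz and $\ell\le Cd$.

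**Lemma 2.2.** *Near each point of $\Lambda$ the following hold, for some $C$ and $N\ge1$.*

1. *If $0<\ell(z)\le s$ and $s$ is small, there is $z^*\in B_{Cs}(z)$ with $\ell(z^*)\ge s$ and*
$$C^{-1}(\ell(z)/s)^N\le v(z)/v(z^*)\le C(s/\ell(z))^N.$$
2. *We have $d\le Cv$.*

*Proof.* On $\{\ell>0\}$ define $\mathcal L=\ell^2\Delta+2Z\cdot\nabla$, and put
$$\tau=\ell\nabla\log v,\qquad \tau_1=\tau\cdot Z/\ell,\qquad \theta=\frac{|\nabla u|^2}{(u+\varepsilon)v}.$$
In coordinates with $\nabla u$ along $e_1$ we have $|\nabla u|^2\Delta\log|\nabla u|=u_{22}^2-u_{11}^2+|\nabla u|v_1$. Therefore
$$\mathcal L\log|\nabla u|=1+\tau_1,\qquad \mathcal L\log v=2\tau_1-|\tau|^2,\qquad \mathcal L\log(u+\varepsilon)=3\theta-\theta^2.$$
It follows that
$$\mathcal L\log\ell=1-\tau_1+|\tau|^2\ge\tfrac34,\qquad \mathcal L\log\frac{\ell^3}{u+\varepsilon}\ge\big(\theta-\tfrac32\big)^2\ge0.\tag{2.6}$$

1\. For a small fixed $\kappa$, both $\ell$ and $v$ stay within a factor $2$ of their central values in $B_{\kappa\ell(z)}(z)$. By (2.6), $\log\ell-|\cdot-z|^2/(32\ell(z)^2)$ is an $\mathcal L$-subsolution there. So at some point of the boundary circle, $\ell\ge(1+\kappa^2/32)\ell(z)$. Repeat this step until $\ell\ge s$.

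2\. Part 1 with a fixed $s$ gives $\ell^N\le Cv$ near the given point, which we take to be $0$. Let $\eta=\rho^2-|z|^2$ and $\sigma=\ell/\eta$. For small $\sigma_0$, on $\{0<\sigma<\sigma_0\}$ we have
$$\mathcal L\log\eta\ge-C\sigma,\qquad \mathcal L\sigma\ge\sigma\,\mathcal L\log\sigma\ge\sigma/2.$$
Hence, for a large $K$ independent of $\varepsilon$, the function
$$\log\frac{\eta^N\ell^3}{u+\varepsilon}+K\sigma$$
is a strict subsolution on this set. It tends to $-\infty$ as $\ell\to0$. On $\{\sigma\ge\sigma_0\}$ we have $\eta^N\ell^3/u\le8\eta^N\ell/v\le C$. The maximum principle, followed by $\varepsilon\to0$, gives $\ell^3\le Cu$ in $B_{\rho/2}$.

For $z\in\Omega_u$, the divergence theorem provides $z'\in\partial B_{d/2}(z)$ with $|\nabla u(z')|\ge dv(z)/4$. Then $d^3\le C\ell(z')^3\le Cu(z')\le Cd^2v(z)$. ∎

### 2.3 A maximum principle

Fix a disc $B$ centred on $\Lambda$, so small that the preceding estimates hold near $\overline B$. For $c\ge0$ put $\Phi^c=z-2\nabla u/(v+c)$ in $\Omega_u$, and $\Phi^c=z$ on $\Lambda$. By Lemmas 2.1 and 2.2 these maps are Lipschitz uniformly in $c$, and
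$$|\Phi^c-z|\le Cd,\qquad|\Phi^c-\Phi^0|\le Cc.\tag{2.7}$$
For a unit vector $e$ and $t\in\mathbb R$, let $\phi=e\cdot\Phi^c-t$. Then $(v+c)\phi=(v+c)(e\cdot z-t)-2\partial_eu$, and so
$$\Delta\big((v+c)\phi\big)=(e\cdot z-t)\mu=\phi\,\mu.\tag{2.8}$$

**Lemma 2.3.** *Let $\varepsilon\ge0$.*

1. *If $G$ is a union of components of $B\cap\{|\phi|>\varepsilon\}$, then $(v+c)(|\phi|-\varepsilon)\chi_G$ is subharmonic in $B$.*
2. *Let $[p,p_i]\subset B$, $1\le i\le4$, be segments with distinct directions, in cyclic order. Suppose that $(-1)^i\phi\ge-\varepsilon$ on $[p,p_i]$ and $(-1)^i\phi(p_i)>\varepsilon$. Then the $p_i$ lie in four different components of $B\cap\{|\phi|>\varepsilon\}$.*

*Proof.* The function in part 1 is continuous and nonnegative. It is subharmonic where it is positive, by (2.8) with $t\pm\varepsilon$ in place of $t$. This proves part 1.

No component $G$ is relatively compact in $B$. Otherwise part 1 would give $v+c=0$ on $G$. Then $G\subset\Lambda$, so $\phi$ would be affine and nonconstant on $G$ but constant on $\partial G$.

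Suppose that a path in $\{\phi>\varepsilon\}$ joins $p_2$ to $p_4$. Close it by the segments through $p$. The resulting curve lies in $\{\phi\ge-\varepsilon\}$, and the broken line $p_1pp_3$ crosses it exactly once. Hence it encloses $p_1$ or $p_3$, and with it a whole component of $\{\phi<-\varepsilon\}$. This is impossible. The pair $p_1,p_3$ is treated in the same way. ∎

## 3 Structure of the coincidence set

### 3.1 An estimate at a gap

**Lemma 3.1.** *There are absolute constants $\varepsilon_0\in(0,\frac1{10})$ and $C$ with the following property. Let $u$ be a solution in $B_1$, let $0<\lambda\le\frac14$, and put $L=\mathbb R\setminus(0,\lambda)$. Suppose that $0,\lambda\in\Lambda$ and that $\operatorname{dist}(\xi,L)\le\varepsilon_0(\lambda+|\xi|)$ for all $\xi\in\Lambda\cap B_1$. Then*
$$\int_{B_{1/2}}\frac{d\mu(\xi)}{(\lambda+|\xi|)^2}\le C\sup_{B_1}u.$$

*Proof.* Consider the functional
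$$\mathcal Tf=\frac{f_{xx}(0)+f_{xx}(\lambda)}{\lambda^2}-\frac{2(f_x(\lambda)-f_x(0))}{\lambda^3}.$$
For smooth $f$ it equals $\lambda^{-3}\int_0^\lambda t(\lambda-t)f_{xxxx}(t)\,dt$. Clearly $\mathcal Tu\ge0$. In (2.1) with $B=B_{1/2}$ we have $\mu(B)\le C\sup u$, and hence $|\mathcal Th|\le C\sup u$. So it suffices to prove that
$$\mathcal TE(\cdot-\xi)\le-C^{-1}(\lambda+|\xi|)^{-2}$$
for the $\xi$ in question.

By scaling, take $\lambda=1$. The left side is continuous in $\xi$, with values in $[-\infty,\infty)$, and equals $-\infty$ at $0$ and $1$. It is negative on the rest of $L$, because $E_{xxxx}(x,0)=-1/(4\pi x^2)$. Compactness gives the claim for bounded $\xi$, and the homogeneity of $E_{xxxx}$ gives it for large $\xi$. ∎

### 3.2 Points where $\Delta u>0$

Let $0$ be a non-isolated point of $\Lambda$ with $v(0)>0$. We normalise so that $D^2u(0)=e_2\otimes e_2$. In a small disc $B$ about $0$, the set $\Lambda$ lies on $\gamma=\{u_y=0\}$. This is a $C^1$ graph, horizontal at $0$, with slope less than $1/10$.

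**Lemma 3.2.** *If $\int_B|\xi|^{-n}d\mu<\infty$ for every $n$, then $0\notin\operatorname{supp}\mu$.*

*Proof.* Suppose that $0\in\operatorname{supp}\mu$. For $p\in\gamma$, let $\gamma_p$ be the arc of $\gamma$ from $0$ to $p$. After a reflection, we may assume that $\mu(\gamma_p)>0$ whenever $\operatorname{Re}p>0$.

*Step 1: complexification.* Let $D$ be the closed part of $B$ above $\gamma$, and let $D^*$ be the complex conjugate of the closed part below $\gamma$. Write $h(z)=h(z,\bar z)$, with $h(z,\zeta)$ holomorphic near the origin. For small $(z,\zeta)\in D\times D^*$ define
$$U=h(z,\zeta)+\frac1{16\pi}\int_B(z-\xi)(\zeta-\bar\xi)\Big[\log(z-\xi)+\log(\zeta-\bar\xi)-2\pi i\chi_{\{\operatorname{Re}\xi>0\}}\Big]d\mu,$$
with arguments in $(-\pi/4,5\pi/4)$. This function is holomorphic in the interior, and $C^1$ up to the boundary by (2.3). For $p\in\gamma$,
$$U(p,\bar p)=u(p)\mp\frac i8\int_{\gamma_p}|p-\xi|^2d\mu,\qquad U_z(p,\bar p)=u_z(p)\mp\frac i8\int_{\gamma_p}(\bar p-\bar\xi)\,d\mu,\tag{3.1}$$
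and similarly for $U_\zeta$.

Put $\sigma(p)=|U(p,\bar p)|$. Since $u\ge0$, $u_{xx}=o(1)$ and $u_y(p)=0$, Taylor's formula gives $|\nabla u(p)|^2\le o(1)u(p)$. With the Cauchy–Schwarz inequality in (3.1), this yields
$$|U_z(p,\bar p)|+|U_\zeta(p,\bar p)|\le o(1)\sqrt{\sigma(p)}.\tag{3.2}$$
As all variables tend to $0$, we also have
$$\begin{aligned}U_z(z,\zeta)-U_z(z,\zeta')&=(\tfrac14+o(1))(\zeta-\zeta'),\\ U_z(z,\bar p)-U_z(p,\bar p)&=-(\tfrac14+o(1))(z-p),\\ U_\zeta(p,\zeta)-U_\zeta(p,\bar p)&=-(\tfrac14+o(1))(\zeta-\bar p).\end{aligned}\tag{3.3}$$
The first line holds because $U_{z\zeta}\to v(0)/4$, by (2.2) and (2.3). In the second line, the difference quotient has the integrand
$$\frac{\bar p-\bar\xi}{z-p}\big(\log(z-\xi)-\log(p-\xi)\big).$$
It is bounded by $C(1+|\log|z-\xi||)$ and tends to $\bar\xi/\xi$. So the quotient tends to $u_{zz}(0)=-1/4$. The third line is symmetric.

*Step 2: a holomorphic function with values in a sector.* By (3.3), $U_z=\frac14(\zeta-z)+o(|z|+|\zeta|)$. For small $z$, the equation $U_z(z,\zeta)=0$ has at most one small solution $\zeta(z)$, and $\zeta(z)=z+o(|z|)$.

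Fix a small $\rho$. Consider the open set of $z\in B_\rho$ for which $(z,\zeta(z))$ exists and is interior to $D\times D^*$. By Rouché's theorem it contains $B_\rho\cap\{y>|x|/2\}$. Let $W$ be its component containing this sector. Then
$$F(z)=U(z,\zeta(z))$$
is holomorphic in $W$ and continuous on $\overline W$.

If $z\in\partial W\cap B_\rho$, then $z=p$ or $\zeta(z)=\bar p$ for some $p\in\gamma$. In either case (3.2) and (3.3) give
$$|z-p|+|\zeta(z)-\bar p|\le o(1)\sqrt{\sigma(p)},\qquad F(z)=(1+o(1))\,U(p,\bar p).\tag{3.4}$$
Now $\operatorname{Re}U(p,\bar p)=u(p)\ge0$. Hence $F$ takes no negative real value on $\partial W\cap B_\rho$, and it vanishes there only at points of $\gamma$ where $\sigma=0$.

*Step 3: $F$ vanishes to finite order.* We have $\sigma>0$ to the right of $0$, so $F\not\equiv0$. Suppose that $\sigma$ vanished on a whole arc to the left of $0$. By (3.4) and Radó's theorem, $F\chi_W$ would be holomorphic in a left half-disc. It vanishes below $\gamma$, so it would vanish identically, which is false.

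We can therefore choose $r<\rho$ such that $\sigma>0$ at both points of $\gamma\cap\partial B_r$, and $F\ne0$ on $\overline W\cap\partial B_r$. Then $F$ omits an interval $(-t_0,0)$ on $\partial(W\cap B_r)$. By degree theory, $F$ takes each value in this interval the same finite number $n_0$ of times in $W\cap B_r$. In particular it has at most $n_0$ zeros there.

For small $s$, then, $\log F$ is holomorphic in $B_{s/2}(is)$ and $|F|<t_0$ in this disc. The image of $\log F$ contains no disc of radius $2\pi(n_0+2)$, since otherwise some value in $(-t_0,0)$ would be taken more than $n_0$ times. Bloch's theorem gives $s|F'(is)/F(is)|\le C$. Consequently
$$|F(is)|\ge C^{-1}s^{C}.\tag{3.5}$$

*Step 4: $F$ vanishes to infinite order.* Fix $n$. Expand the integrand of $U$ in Taylor series where $|\xi|>2(|z|+|\zeta|)$, and use the hypothesis on $\mu$ for the remaining $\xi$. We obtain a polynomial $P$, with $P_z(0)=0$ and $P_{z\zeta}(0)=\frac14$, such that
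$$|U-P|+|U_z-P_z|=O(|z|^n)$$
at the points $(is,\zeta(is))$ and at the points $(p,\bar p)$, $p\in\gamma$.

Let $\zeta_P(z)$ solve $P_z=0$. The function $F_P(z)=P(z,\zeta_P(z))$ is holomorphic in a full neighbourhood of $0$. For $p\in\operatorname{supp}\mu$, (3.1) shows that $U(p,\bar p)$ and $U_z(p,\bar p)$ are $O(|p|^n)$. Hence $F_P(p)=O(|p|^n)$. Such points accumulate at $0$, so $F_P(z)=O(|z|^n)$. Thus $F(is)=O(s^n)$ for every $n$, contradicting (3.5). ∎

**Proposition 3.3.** *Near $0$, the set $\Lambda$ is a subarc of $\gamma$, with $0$ as an interior point or an endpoint.*

*Proof.* Otherwise there is a sequence of components of $\gamma\setminus\Lambda$ whose endpoints $a,b\in\Lambda$ tend to $0$. We may assume that their real parts satisfy $0<a_1<b_1$. We have $0\in\operatorname{supp}\mu$, since otherwise $u$ and $\gamma$ would be analytic near $0$.

Apply Lemma 3.1 in a disc of fixed small radius about $a$, with axis along $b-a$. By Fatou's lemma, $\int_B|\xi|^{-2}d\mu<\infty$. By Lemma 3.2 there is therefore an even $m\ge2$ with
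$$\int_B|\xi|^{-m}d\mu<\infty,\qquad\int_B|\xi|^{-m-2}d\mu=\infty.\tag{3.6}$$

*Step 1: expansion of $u$.* Let $K(z,\xi)$ be $E(z-\xi)$ minus its Taylor polynomial of degree $m+2$ at $z=0$. It is homogeneous of degree $2$ in $(z,\xi)$, and
$$|K|+|z||\nabla_zK|+|z|^2|K_{zz}|\le C|z|^{m+2}|\xi|^{-m}\min(1,|z|/|\xi|).$$
Thus $R=\int_BK(\cdot,\xi)\,d\mu$ satisfies
$$|R|+|z||\nabla R|+|z|^2|R_{zz}|=o(|z|^{m+2}).$$
The function $u-R$ is analytic. By the Morse lemma with a parameter,
$$u=\tfrac12g^2+f_0(x)+R,$$
where $g=y+O(|z|^2)$ and $f_0$ are analytic.

On $\Lambda$, the equation $u_y=0$ gives $g=o(|z|^{m+1})$. The equation $u=0$ then gives $f_0=O(x^{m+3})$.

Let $\tau$ and $n$ be the unit tangent and normal of the segment $[a,b]$. We have $\partial_nu(a)=\partial_nu(b)=0$ and $|R_{\tau n}|\le2|R_{zz}|$. Subtracting the two equations yields
$$|g(b)-g(a)|=o(b_1^m)|b-a|.\tag{3.7}$$

*Step 2: a curve across the gap.* Let $q(t)=q_0+q_1t$ satisfy $a_1^mq(a_1)=g(a)$ and $b_1^mq(b_1)=g(b)$. By (3.7), $q_1=o(1)$ and $q_0=o(a_1)$. Define $z(t)=t+iy(t)$ by $g(z(t))=t^mq(t)$. These curves pass through $a$ and $b$. They are uniformly analytic near $t=0$, and $y(0)=y'(0)=0$.

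Put
$$f(t)=u(z(t))=\tfrac12t^{2m}q(t)^2+f_0(t)+R(z(t)),\qquad \mathcal Df=(t^{-m}f''')'.$$
On $(a_1,b_1)$, the operator $\mathcal D$ applied to the first two terms is uniformly bounded. The same holds for the part of $R$ coming from $|\xi|\ge\delta$, for fixed $\delta$, since that part is analytic and $O(|z|^{m+3})$.

If $\xi\in\Lambda\cap B_\delta$, then $\xi$ lies to the left of $a$ or to the right of $b$. So both $\xi$ and $z(t)-\xi$ are almost horizontal. For small $\delta$, Lemma B.1 gives
$$\mathcal Df(t)\le C-\frac1{8\pi}\int_{B_\delta}\frac{d\mu(\xi)}{|\xi|^m(|\xi|+2b_1)^2},\qquad a_1<t<b_1.$$
By (3.6), the right side is negative for gaps close to $0$.

Thus $t^{-m}f'''$ is strictly decreasing, and $f''$ has no interior local minimum. On the other hand, $f\ge0$ and $f=f'=0$ at both endpoints. So $f''\ge0$ at both endpoints, and therefore $f''>0$ between them. This contradicts $f'(a_1)=f'(b_1)$. ∎

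### 3.3 Points where $\Delta u=0$

In this subsection $0\in\Gamma_u$ and $v(0)=0$. The origin is not isolated in $\Lambda$, since otherwise $v$ would be harmonic with a strict minimum at $0$. Fix a disc $B$ about $0$ as in Section 2.3.

Call a unit vector $e$ *exceptional* if there are disjoint sets $G_1,\dots,G_4$, each a union of components of $B\cap\{e\cdot\Phi^0\ne0\}$, such that the functions $w_i=v|e\cdot\Phi^0|\chi_{G_i}$ satisfy
$$\liminf_{r\to0}\ r^{-8}\prod_{i=1}^4\sup_{B_r}w_i>0.$$

**Lemma 3.4.** *Any two exceptional vectors are parallel.*

*Proof.* Choose $a_k\in\Lambda\setminus\{0\}$ with $r_k=|a_k|\to0$. Along a subsequence, $\Phi_k=\Phi^0(r_k\cdot)/r_k$ converges locally uniformly to a Lipschitz map $\Phi_\infty$. We may also assume that $\Lambda/r_k\to\Lambda_\infty$, meaning that the distance functions converge locally uniformly. The map $\Phi_\infty$ fixes $\Lambda_\infty$, and this set contains $0$ and a unit vector.

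Let $e$ be exceptional. By Lemma A.1, suitable multiples of $w_i(r_k\cdot)$ converge to $|x'y'|\chi_{Q_i}$, where the $Q_i$ are the quadrants of some Cartesian coordinates $x',y'$.

Suppose that $e\cdot\Phi_\infty(z)\ne0$. For large $k$, a fixed disc about $z$ lies in one component of $\{e\cdot\Phi_k\neq0\}$, so it meets at most one of the sets $G_i/r_k$. Hence $z$ is not on the axes, and the disc lies in $G_i/r_k$, where $z\in Q_i$. On this disc, suitable multiples $v_k$ of $v(r_k\cdot)$ are bounded and converge in $L^2$ to the positive function $|x'y'|/|e\cdot\Phi_\infty|$. By (2.8),
$$|e\cdot\Phi_k|\,\Delta v_k=\Delta\big(v_k|e\cdot\Phi_k|\big)\to0.$$
So the limit of $v_k$ is harmonic near $z$.

Now suppose that two independent vectors $e,e'$ are exceptional. The preceding argument applies, with $e$ or $e'$, at every point of $\Lambda_\infty\setminus\{0\}$. Off $\Lambda_\infty$, Harnack's inequality gives the same conclusion. Since $\mathbb R^2\setminus\{0\}$ is connected, one normalisation $v_k$ converges throughout this set to a positive harmonic function. That function is constant.

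Passing to the limit in $\Delta(v_k\Phi_k)=z\,\Delta v_k$, we see that $\Phi_\infty$ is harmonic off the origin. Being Lipschitz, it is linear. Each of $e\cdot\Phi_\infty$ and $e'\cdot\Phi_\infty$ vanishes on a pair of perpendicular lines, so $\Phi_\infty=0$. But $\Phi_\infty$ fixes a unit vector. ∎

A *blow-up sequence* is a sequence
$$u_k(z)=\frac{u(a_k+r_kz)}{A_kr_k^2},\qquad a_k\in\Lambda,\quad a_k\to0,\quad r_k\to0,\quad A_k>0,$$
whose coincidence sets $\Lambda_k$ converge to a set $\Lambda_\infty$. We may also compose with rotations, since these converge along a subsequence.

Given a component $O$ of $\mathbb R^2\setminus\Lambda_\infty$, choose $A_k$ so that $v_k=\Delta u_k$ equals $1$ at a fixed point of $O$. Then
$$C^{-1}r_k\le A_k\to0,\tag{3.8}$$
by Lemma 2.2. Along a subsequence, $u_k\to u_\infty$ smoothly in $O$, and $u_\infty$ satisfies (2.5) there. We define $v_\infty$ and $\Phi_\infty^c$ from $u_\infty$.

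**Lemma 3.5.** *In each component $O$, one of the following holds:*

- **(A)** $\det D\Phi^0_\infty\ge0$;
- **(B)** *$e\cdot\Phi_\infty^c$ is constant for some unit vector $e$ and some $c\ge0$.*

*The set $\Lambda_\infty$ is the plane, a half-plane, a strip, a solid ellipse, a solid parabola, or a subset of a line.*

*Proof.* Assume that (B) fails. Suppose that $e\cdot\Phi^c_\infty$ has a critical point $p\in O$, with value $t$. We claim that $e$ is exceptional.

The function $(v_\infty+c)(e\cdot\Phi_\infty^c-t)$ is harmonic and not identically zero, and it vanishes at least to second order at $p$. Hence there are four segments $[p,p_i]$, in cyclic order, on which it has alternating strict signs away from $p$. The functions
$$\phi_k=e\cdot(\Phi^{cA_k}-a_k)-tr_k$$
satisfy $\phi_k(a_k+r_k\cdot)/r_k\to e\cdot\Phi^c_\infty-t$ in $O$. For a small fixed $\varepsilon>0$, Lemma 2.3 gives four different components $G_{ik}$ of $B\cap\{|\phi_k|>\varepsilon r_k\}$, containing the points $a_k+r_kp_i$.

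Put $f_{ik}=(|\phi_k|-\varepsilon r_k)\chi_{G_{ik}}$. The functions $(v+cA_k)f_{ik}$ are subharmonic. At $a_k+r_kp_i$ they are at least $C^{-1}A_kr_k\ge C^{-1}r_k^2$, by (3.8). Lemma A.1 therefore gives
$$\prod_i\sup_{B_r(a_k)}(v+cA_k)f_{ik}\ge C^{-1}r^8,\qquad Cr_k\le r\le r_0.$$
The $f_{ik}$ are uniformly Lipschitz, and $\phi_k\to e\cdot\Phi^0$ uniformly by (2.7). Along a subsequence, then, $f_{ik}\to|e\cdot\Phi^0|\chi_{G_i}$, where the $G_i$ are disjoint unions of components. This proves the claim.

By Lemma 3.4, all zeros of $\det D\Phi_\infty^c$ are critical points of $e_*\cdot\Phi_\infty^c$ for a single vector $e_*$. These critical points are isolated, by the local form of a harmonic function. So for each $c\geq0$ the determinant has one strict sign off a discrete subset of $O$. This sign is locally constant in $c$. It is positive for large $c$, since $\Phi^c_\infty\to z$. Thus (A) holds.

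It remains to describe $O$. In case (B), $\partial O$ lies on a line by (2.7). In case (A), we drop the subscript $\infty$ and use complex notation:
$$\Phi^0_z=\frac{4u_{\bar z}v_z}{v^2},\qquad\Phi^0_{\bar z}=\frac{4u_{\bar z}v_{\bar z}}{v^2}-\frac{4u_{\bar z\bar z}}v.$$
Since $|\Phi^0_{\bar z}|\le|\Phi^0_z|$, we obtain $|u_{zz}|\le Cd|v_z|$. If $v_z\equiv0$, then $\nabla u=\frac v2(z-z_0)$ for some $z_0$, and (2.5) forces $\partial O=\{z_0\}$. Otherwise $T=4u_{zz}/v_z$ has removable singularities, and
$$T_{\bar z}=1,\qquad|T|\le Cd\le C|z|\qquad\text{in }O.\tag{3.9}$$

Let $f$ be holomorphic and integrable in $O$. Integrate $(fT)_{\bar z}=f$ against cutoff functions that vanish near $\partial O$ and near infinity. By (3.9) the error terms tend to zero, so $\int_Of=0$. Sakai's theorem [16] states that a planar domain with this property is the exterior of an ellipse, the exterior of a parabola, or has its boundary on a line. The components of $\mathbb R^2\setminus\Lambda_\infty$ are disjoint, so the description of $\Lambda_\infty$ follows. ∎

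**Lemma 3.6.** *Suppose that $\Lambda_\infty\subset\{y=0\}$, and that $v_k$ is bounded at one point of each open half-plane. Then a subsequence of $u_k$ converges in $C^1_{loc}(\mathbb R^2)$ to a solution $u_\infty$. If $2\partial_yu_\infty=(v_\infty+c)y$, then $v_\infty\ge c$ in $\mathbb R^2$, and $2\partial_x^2u_\infty=v_\infty-c$ on $\{y=0\}$.*

*Proof.* By Harnack's inequality, $v_k$ is locally bounded off $\Lambda_\infty$. Put $\ell_k=|\nabla u_k|/v_k$. Lemma 2.2, part 1, with $s=r_k$ gives $\ell_k^Nv_k\le C_R$ in $B_R$. That is,
$$|\nabla u_k|\le C_Rv_k^{1-1/N}.$$
Let $z$ maximise $(R-|z|)^Nv_k(z)$, and put $s=(R-|z|)/2$. Subharmonicity and the divergence theorem give
$$v_k(z)\le\frac2s\sup_{B_s(z)}|\nabla u_k|\le\frac{C_R}sv_k(z)^{1-1/N}.$$
So $s^Nv_k(z)\le C_R$. Thus $v_k$ and $u_k$ are locally bounded, and compactness follows.

The limit is a solution, so it is $C^2$. Dividing the assumed equation by $y$ gives the identity on the axis. Hence $v_\infty\ge c$ on $\Lambda_\infty$. The function $(c-v_\infty)_+$ is therefore subharmonic and bounded in the plane, and it vanishes at $0$. It is identically zero. ∎

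**Proposition 3.7.** *Every $\Lambda_\infty$ is convex.*

*Proof.* By Lemma 3.5, we need only exclude a subset of a line with a gap. After changing centres, scales and axes, we may assume that
$$\Lambda_\infty\subset\mathbb R\setminus(0,1),\qquad0,1\in\Lambda_k\ \text{ for all }k.$$
The complement of $\Lambda_\infty$ is connected, and Lemma 3.6 gives a solution $u_\infty$ in $\mathbb R^2$.

*Step 1: $u_\infty$ is a multiple of $y^2$.* In case (A), (3.9) shows that $\bar z-T$ extends to an entire function of linear growth that fixes $0$ and $1$. So $T=\bar z-z$. On $(0,1)$ this gives $\partial_z^2u_\infty=0$, and hence $\partial_x^2u_\infty=v_\infty/2>0$. This is impossible, since $\partial_xu_\infty$ vanishes at both endpoints.

Thus (B) holds, necessarily in the form $2\partial_yu_\infty=(v_\infty+c)y$. By Lemma 3.6, $u_\infty$ is convex on $[0,1]$. It therefore vanishes there, and $v_\infty=c$ on $(0,1)$. The strong minimum principle gives $v_\infty\equiv c>0$. It follows that $u_\infty=cy^2/2$. We renormalise so that $c=1$.

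*Step 2: passing to a larger scale.* Let $\rho_k$ be the first $R\ge1$ at which
$$\sup_{B_R}|u_k-y^2/2|=\tfrac12\varepsilon_0^2R^2.$$
By Step 1, $\rho_k\to\infty$. Since $A_k\to0$ and $0\in\Gamma_u$, the radius $\rho_k$ exists and $r_k\rho_k\to0$. So a subsequence of $\tilde u_k=u_k(\rho_k\cdot)/\rho_k^2$ is again a blow-up sequence. We may assume that it converges in $B_1$ to a solution $\tilde u$.

If $\xi\in\Lambda_k$ and $2\le|\xi|\le\rho_k$, then $|\operatorname{Im}\xi|\le\varepsilon_0|\xi|$. Together with $\Lambda_k\to\Lambda_\infty$, this verifies the hypothesis of Lemma 3.1 for $\tilde u_k$, with $\lambda_k=1/\rho_k$. Hence
$$\int_{B_{1/2}}(\lambda_k+|\xi|)^{-2}d\tilde\mu_k\le C,\qquad\int_{B_{1/2}}|\xi|^{-2}d\tilde\mu<\infty.\tag{3.10}$$
The mean of $D^2E(\cdot-\xi)$ over $B_{\lambda_k}$ is bounded by $C(1+|\log(\lambda_k+|\xi|)|)$. By (2.1) and (3.10), the means of $D^2\tilde u_k$ over $B_{\lambda_k}$ therefore tend to $D^2\tilde u(0)$. These are the means of $D^2u_k$ over $B_1$. Thus $D^2\tilde u(0)=e_2\otimes e_2$.

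*Step 3: rigidity.* Let $O^\pm$ be the components, for the new blow-up sequence, that contain the points $(0,\pm s)$ for small $s>0$. Since $\tilde v$ is continuous, and harmonic in $B_{s/2}((0,\pm s))$, we have $s|\nabla\tilde v(0,\pm s)|\to0$. Consequently
$$D\tilde\Phi^c(0,\pm s)\to\operatorname{diag}\Big(1,\frac{c-1}{c+1}\Big)\qquad\text{as }s\to0.$$
So (A) fails in $O^\pm$, and (B) holds with $e=\pm e_2$, $c=1$ and constant $0$. In particular $\partial O^\pm\subset\{y=0\}$.

By Lemma 3.6, $\tilde u_k\to\tilde u$ locally uniformly in $\mathbb R^2$, and $\tilde v\ge1=\tilde v(0)$. By (3.10), the mean of $\tilde v-1$ over $\partial B_r$ is $O(r^2)$. Hopf's lemma in the two half-planes forces $\tilde v\equiv1$. Hence $\tilde u=y^2/2$, which contradicts $\sup_{B_1}|\tilde u_k-y^2/2|=\varepsilon_0^2/2$. ∎

### 3.4 Local connectedness

**Theorem 3.8.** *Let $u$ be a solution in $\Omega\subset\mathbb R^2$. Every point of $\Lambda$ has a neighbourhood in which any two distinct points $a,b\in\Lambda$ are joined by a curve in $\Lambda\cap B_{3|a-b|}(a)$. In particular, every compact subset of $\Omega$ meets only finitely many components of $\Lambda$.*

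*Proof.* This is clear at isolated and interior points of $\Lambda$. At the other points where $v>0$, it follows from Proposition 3.3.

Near a free boundary point where $v=0$, Proposition 3.7 and compactness give
$$d\Big(\frac{a+b}2\Big)\le\frac{|a-b|}{10}\qquad\text{for all }a,b\in\Lambda.$$
Insert such an approximate midpoint between $a$ and $b$, and repeat. At each step the distances between consecutive points are multiplied by at most $3/5$. The limit is a curve in $\Lambda$ that stays within $\frac52|a-b|$ of $a$. ∎

## 4 Regularity of the solution

Near an isolated or interior point of $\Lambda$, the solution is biharmonic. So let $0\in\Gamma_u$ be non-isolated in $\Lambda$, and fix a small disc $B$ about $0$. By Theorem 3.8, all points of $\Lambda$ near $0$ are joined in $\Lambda$ to one fixed point other than $0$. Hence, for some $\rho>0$,
$$\partial B_r(a)\cap\Lambda\ne\emptyset\qquad\text{for all }a\in\Lambda\cap B_\rho,\quad0<r<\rho.\tag{4.1}$$
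We may assume that (2.4) holds on $\Lambda\cap B$, and that $B_{4\rho}\subset B$.

### 4.1 The Hessian on the coincidence set

**Proposition 4.1.** *The restriction of $D^2u$ to $\Lambda$ is Lipschitz near $0$.*

*Proof.* *Step 1: $\mu(B_R(a))\le CR^\alpha$ for some $\alpha>0$.* For $a\in\Lambda\cap B_\rho$ and $R<\rho/2$, put
$$X(R)=R+\int_B\min\Big(1,\frac R{|\xi-a|}\Big)d\mu,\qquad Y(R)=\int_B\log_+\frac R{|\xi-a|}\,d\mu.$$
For $r\in[R,2R]$ choose $b\in\Lambda\cap\partial B_r(a)$. By (2.4) and (2.2),
$$|v(b)-v(a)|\le4|u_{zz}(b)-u_{zz}(a)|\le CX(R).$$
The first formula in (2.2) then gives
$$\int_B\log\Big|1-\frac r{|\xi-a|}\Big|\,d\mu\le CX(R).$$
Averaging over $r\in[R,2R]$, we get $Y(R)\le CX(R)$. Therefore
$$\int_0^RX(r)\frac{dr}r=X(R)+Y(R)\le CX(R).$$
Integrating this differential inequality gives $X(R)\le CR^\alpha$, uniformly in $a$. We take $\alpha\in(0,1)$ irrational.

*Step 2: expansion where $v>0$.* Let $a\in\Lambda\cap B_{\rho/2}$ with $c_a=v(a)>0$, and let $\nu_a$ be as in (2.4). Put
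$$\psi_a=(v+c_a)\,\nu_a\cdot(z-a)-2\nu_a\cdot\nabla u.$$
Then $\psi_a=o(|z-a|)$, and $|\Delta\psi_a|\le c_a^{-1}|\psi_a|\mu$ by (2.8).

Suppose that $\psi_a=O(|z-a|^\beta)$, with $\beta+\alpha\notin\mathbb Z$. By Step 1 and the Taylor expansion of the logarithmic kernel, $\psi_a$ is a harmonic polynomial plus $O(|z-a|^{\beta+\alpha})$. Starting from $\beta=1$, we reach after finitely many steps
$$\psi_a=Q_a(z-a)+O(|z-a|^{2+\alpha}),\tag{4.2}$$
where $Q_a$ is a homogeneous harmonic quadratic. The remainder is uniform as long as $c_a$ is bounded below.

If $Q_a\ne0$, apply Lemma 2.3 with $\varepsilon=0$ along the four extremal directions of $Q_a$. Then apply Lemma A.1, part 1, at $a$, and let $r\to0$. Since $\psi_a$ is uniformly bounded in $B$, we obtain
$$\|Q_a\|\le C,\tag{4.3}$$
with $C$ independent of $a$ and $c_a$.

Now let $b\in\Lambda$ and $r=|b-a|$, with $r$ sufficiently small depending on $a$. Choose $\nu_b$ close to $\nu_a$. By (4.2) and (4.3), $|\psi_a|+|\psi_b|\le Cr^2$ in $B_{3r}(a)$. Evaluating $\psi_a(b)$ and $\psi_b(a)$ gives
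$$c_a\big(|\nu_a\cdot(b-a)|+|\nu_b\cdot(b-a)|\big)\le Cr^2,$$
and hence $c_a|\nu_a-\nu_b|\le Cr$. Evaluating $\psi_b-\psi_a$ at $b+r\nu_b$ then gives $|c_a-c_b|\le Cr$. Thus
$$\limsup_{\Lambda\ni b\to a}\frac{|D^2u(b)-D^2u(a)|}{|b-a|}\le C_*,\tag{4.4}$$
with $C_*$ independent of $a$.

*Step 3: the Lipschitz bound.* Let $a,b\in\Lambda$ be near $0$, with $r=|a-b|$ and $v(a)\ge v(b)$. If $v(a)\le100C_*r$, the bound follows from (2.4).

Otherwise join $a$ to $b$ by a simple arc in $\Lambda\cap B_{3r}(a)$. As long as $v>0$ on this arc, it is $C^1$ with normal $\nu$, and (4.4) applies along it. Over an initial length of at most $4r$, the Hessian changes by at most $v(a)/25$. So $v$ stays positive and the tangent turns by less than $1/10$. Since the arc stays in $B_{3r}(a)$, its length is less than $4r$. Hence $|D^2u(a)-D^2u(b)|\le4C_*r$. ∎

### 4.2 $C^{2,1/2}$-regularity

**Theorem 4.2.** *Every solution in a domain $\Omega\subset\mathbb R^2$ belongs to $C^{2,1/2}_{loc}(\Omega)$.*

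*Proof.* We use Beurling's estimate [11]. It states that if a closed set $\Lambda$ meets every circle $\partial B_r(a)$, $0<r<R$, then the harmonic measure of $\partial B_R(a)$ in $B_R(a)\setminus\Lambda$, seen from $z$, is at most $C(|z-a|/R)^{1/2}$.

Let $a\in\Lambda$ be near $0$, and decrease $\rho$ if necessary. Let $\omega_z$ be harmonic measure in $B_\rho(a)\setminus\Lambda$. By (4.1),
$$\omega_z(\{|\xi-a|\ge R\})\le C(|z-a|/R)^{1/2},\qquad R\le\rho.$$
The function $v$ is continuous, harmonic off $\Lambda$, and Lipschitz on $\Lambda$. Therefore
$$|v(z)-v(a)|\le C\int|\xi-a|\,d\omega_z\le C\int_0^\rho\Big(\frac{|z-a|}R\Big)^{1/2}dR\le C|z-a|^{1/2}.$$
With interior estimates for harmonic functions, this gives $v\in C^{1/2}$ near $0$. Schauder's theorem completes the proof. ∎

**Theorem 4.3.** *There is a set $S\subset\Gamma_u$, with no accumulation point in $\Omega$, such that $u\in C^{2,\alpha}_{loc}(\Omega\setminus S)$ for every $\alpha<1$.*

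*Proof.* For $a\in\Lambda$ put
$$\beta(a,r)=\frac1r\min_{|e|=1}\max_{|s|\le r}d(a+se).$$
Call $a$ *flat* if $\beta(a',r)\to0$ as $\Lambda\ni a'\to a$ and $r\to0$.

Near a flat point, Theorem 3.8 shows that each small disc $B_r(a')$ is crossed by a curve in $\Lambda$ lying within $o(r)$ of a diameter. Compare with a half-disc and iterate over scales. The harmonic measure bound in the preceding proof then holds with any exponent $\alpha<1$, and so $u\in C^{2,\alpha}$ near the point.

It remains to show that all points of $\Lambda\setminus\{0\}$ near $0$ are flat. If $v(0)>0$, this follows from Proposition 3.3. Let $v(0)=0$. By Lemma 3.5 and Proposition 3.7, each $\Lambda_\infty$ either contains a line through the origin, or has $\beta(0,R)\to1$ as $R\to\infty$. By compactness there is $M$ such that, for small $|a|$ and $r$,
$$\beta(a,\cdot)\le\tfrac12\text{ on }[r,Mr]\quad\Longrightarrow\quad\beta(a,\cdot)\le\tfrac12\text{ on }[r/2,r].$$

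Call $a$ *good* if $\beta(a,\cdot)<\frac12$ on some such interval $[r,Mr]$. This condition is open in $a$, and by iteration it gives $\beta\le\frac12$ at all smaller scales. Hence a good point is flat, by Proposition 3.3 or by the above alternative applied at that point.

Suppose that $a_k\to0$, where $a_k\in\Lambda\setminus\{0\}$ are not good. Then $0$ is not good either. Along a subsequence, $a_k/|a_k|\to a$ and $\Lambda/|a_k|\to\Lambda_\infty$. At any point of $\Lambda_\infty$ other than an endpoint of a segment or half-line, $\beta$ tends to zero at small scales. So both $0$ and $a$ are endpoints, and $\Lambda_\infty=[0,a]$. This contradicts (4.1). ∎

### 4.3 The results are sharp

The solution $r^{5/2}\big(\cos\frac\varphi2-\frac15\cos\frac{5\varphi}2\big)$, $|\varphi|\le\pi$, found in [1], has Laplacian $6r^{1/2}\cos\frac\varphi2$. So the exponent in Theorem 4.2 is optimal, and the set $S$ can be nonempty. Our methods do not decide whether $u$ is $C^{2,1}$ outside $S$.

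**Example 4.4.** Let $u_\delta=0$ for $|z|\le\delta$, and otherwise let
$$u_\delta=\frac{(|z|^2+\delta^2)\log(|z|/\delta)-|z|^2+\delta^2}{|\log\delta|}.$$
Then $\Delta u_\delta=4\log_+(|z|/\delta)/|\log\delta|$. As $\delta\to0$, these solutions stay bounded in $B_1$, but their Laplacians are not equicontinuous. Thus the $C^{2,1/2}$ norm cannot be bounded in terms of $\sup u$, in agreement with [5].

Now take disjoint discs $B_{s_k}(z_k)$ shrinking to $0$. Let $\eta_k$ be smooth cutoffs, positive exactly in these discs and equal to $1$ in $B_{s_k/2}(z_k)$. Put
$$u=\sum_k\varepsilon_k\eta_k\,u_{\delta_k}(\cdot-z_k).$$
If $\varepsilon_k\to0$ fast enough, then for all choices of $\delta_k\le s_k/4$ we have $\Delta^2u=\mu+f$. Here $f\in C^\infty$, and $\mu\ge0$ is supported in $\{u=0\}$. If $\Delta^2\varphi=-f$, then $u+\varphi$ solves the problem with the $C^\infty$ obstacle $\varphi$. Each disc $\overline B_{\delta_k}(z_k)$ is a component of its coincidence set. Choosing $\delta_k\le e^{-1/\varepsilon_k}$, we also find that $\Delta u$ is not Hölder continuous in any neighbourhood of $0$.

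## Appendix A. Carleman's inequality for four functions

The following lemma is a form of the classical argument of [6]; see also [3].

**Lemma A.1.** *Let $w_1,\dots,w_4\ge0$ be bounded subharmonic functions in $B_{r_0}$, with $w_iw_j=0$ for $i\ne j$. Put $\Theta(r)=r^{-8}\prod_i\sup_{B_r}w_i$.*

1. *For $r\le R\le r_0$ we have $\Theta(r)\le C\Theta(R)$, with an absolute constant $C$.*
2. *Suppose that $\liminf_{r\to0}\Theta(r)>0$, and let $r_k\to0$. Along a subsequence, suitable positive multiples of $w_i(r_k\cdot)$ are locally bounded and converge in $L^2_{loc}$ to $|x'y'|\chi_{Q_i}$. Here the $Q_i$ are the four quadrants of some Cartesian coordinates.*

*Proof.* Let $I_i(r)$ be the mass in $B_r$ of the measure $\Delta(w_i^2)\ge2|\nabla w_i|^2$. Let $\theta_i(r)$ be the angular measure of $\{w_i>0\}\cap\partial B_r$. For almost every $r$ at which all $I_i$ are positive, Wirtinger's inequality gives
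$$I_i'(r)\ge2\int_{\partial B_r}|\nabla w_i|^2\ge\frac{4\pi}{r\theta_i}\int_{\partial B_r}w_i\partial_rw_i=\frac{2\pi}{r\theta_i}I_i(r).$$
Since $\sum\theta_i\le2\pi$, we have $\sum2\pi/\theta_i\ge16$. So $\Pi(r)=r^{-16}\prod I_i(r)$ is nondecreasing.

Testing with a cutoff gives $I_i(r)\le C\sup_{B_{2r}}w_i^2$. If $\Theta(r)>0$, then each $w_i$ has a zero on almost every larger circle. Poincaré's inequality on circles and the sub-mean value property then give $\sup_{B_r}w_i^2\le CI_i(4r)$. Part 1 follows.

In part 2 we have $\Pi(0+)>0$. Divide $w_i(r_k\cdot)$ by $I_i(r_k)^{1/2}$. For the rescaled functions, $I_i(1)=1$ and $\Pi\to1$. So they are locally bounded in $L^\infty\cap W^{1,2}$, and any limit has $\Pi\equiv1$. Equality in the inequalities above forces $\theta_i=\pi/2$, a sine profile on one arc, and $r\partial_rw_i=2w_i$. ∎

## Appendix B. A kernel estimate

Let $m$, $K$ and $\mathcal D$ be as in Proposition 3.3. Let $z(t)=t+iy(t)$, with $y(0)=y'(0)=0$ and $\|y\|_{C^4}\le C_0$.

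**Lemma B.1.** *There is $\delta=\delta(m,C_0)>0$ with the following property. Suppose that $0<t<\delta$ and $|\xi|<\delta$, and that $\xi$ and $z(t)-\xi$ are nonzero and make angles less than $\delta$ with the real line. Then*
$$\mathcal D\big[K(z(t),\xi)\big]\le-\frac1{8\pi}|\xi|^{-m}|z(t)-\xi|^{-2}.$$

*Proof.* For real $t$ and $\xi$ we have $\partial_t^3E(t-\xi)=1/(4\pi(t-\xi))$. Subtracting the Taylor polynomial gives
$$\partial_t^3K(t,\xi)=\frac{(t/\xi)^m}{4\pi(t-\xi)},\qquad\mathcal DK=-\frac1{4\pi|\xi|^m(t-\xi)^2}.$$

Let $\mathcal D_0=\partial_rr^{-m}\partial_r^3$, taken along the ray through $z$. We claim that
$$|\xi|^m|z-\xi|^2\,\mathcal D_0K\to-\frac1{4\pi}$$
uniformly as the directions of $z$, $\xi$ and $z-\xi$ become horizontal.

For $|z|\le|\xi|/2$, write $K=\sum_{n\ge m+3}c_nr^n|\xi|^{2-n}$. The $c_n$ are uniformly bounded continuous functions of the angle between $z$ and $\xi$. The operator $\mathcal D_0$ annihilates the first term, and the claim follows by uniform convergence.

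For $|z|\ge|\xi|/2$, differentiate $E(z-\xi)$ and its Taylor polynomial separately. The expression in the claim is then a polynomial in the bounded ratios $|\xi|/|z|$ and $|z-\xi|/|z|$, with coefficients continuous in the three directions. The claim follows by compactness.

Finally, $z'(t)=z/|z|+O(t)$ and $|z|=t(1+O(t^2))$. By the chain rule,
$$\big|\mathcal D[K(z(t),\xi)]-\mathcal D_0K\big|\le Ct^{-m}\big(t|D^4K|+|D^3K|+t^{-1}|D^2K|+t^{-1}|DK|\big).$$
For $1\le j\le4$ we have
$$|D^jK|\le\begin{cases}Ct^{m+3-j}|\xi|^{-m-1},&|z|\le|\xi|/2,\\ Ct^{m+4-j}|\xi|^{-m}|z-\xi|^{-2},&|z|\ge|\xi|/2.\end{cases}$$
So the difference is at most $C(t+|\xi|)|\xi|^{-m}|z-\xi|^{-2}$, and the lemma follows for small $\delta$. ∎

## References

[1] G. Aleksanyan, Regularity of the free boundary in the biharmonic obstacle problem, *Calc. Var. PDE* 58 (2019); arXiv:1603.06819.

[2] G. Alessandrini, V. Nesi, Univalent σ-harmonic mappings, *Arch. Ration. Mech. Anal.* 158 (2001).

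[3] H. W. Alt, L. A. Caffarelli, A. Friedman, Variational problems with two phases and their free boundaries, *Trans. Amer. Math. Soc.* 282 (1984).

[4] M. S. Baouendi, L. P. Rothschild, A local Hopf lemma and unique continuation for harmonic functions, *Int. Math. Res. Not.* (1993).

[5] L. A. Caffarelli, A. Friedman, The obstacle problem for the biharmonic operator, *Ann. Scuola Norm. Sup. Pisa* (4) 6 (1979), 151–184.

[6] T. Carleman, Sur une inégalité différentielle dans la théorie des fonctions analytiques, *C. R. Acad. Sci. Paris* 196 (1933).

[7] D. Danielli, A. Haj Ali, A survey on obstacle-type problems for fourth order elliptic operators, arXiv:2211.09311.

[8] M. Fazly, J. Wei, X. Xu, A pointwise inequality for the fourth order Lane–Emden equation, arXiv:1310.2275.

[9] J. Frehse, Zum Differenzierbarkeitsproblem bei Variationsungleichungen höherer Ordnung, *Abh. Math. Sem. Univ. Hamburg* 36 (1971).

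[10] J. Frehse, On the regularity of the solution of the biharmonic variational inequality, *Manuscripta Math.* 9 (1973).

[11] J. B. Garnett, D. E. Marshall, *Harmonic Measure*, Cambridge University Press, 2005.

[12] X. Huang, S. G. Krantz, D. Ma, Y. Pan, A Hopf lemma for holomorphic functions and applications, *Complex Variables* 26 (1995).

[13] M. Lakner, Finite order vanishing of boundary values of holomorphic mappings, *Proc. Amer. Math. Soc.* 112 (1991), 521–527.

[14] H. Lewy, On the coincidence set in variational inequalities, *J. Differential Geom.* 6 (1972).

[15] Q. A. Ngô, V. H. Nguyen, Q. H. Phan, A pointwise inequality for a biharmonic equation with negative exponent and related problems, arXiv:1705.02726.

[16] M. Sakai, Null quadrature domains, *J. Analyse Math.* 40 (1981), 144–154.

[17] M. Sakai, Regularity of a boundary having a Schwarz function, *Acta Math.* 166 (1991).

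[18] B. Schild, On the coincidence set in biharmonic variational inequalities with thin obstacles, *Ann. Scuola Norm. Sup. Pisa* (4) 13 (1986), 559–616.
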